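\documentclass[a4paper]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dth}{\mathcal{D}}
\newcommand{\Kop}{\mathcal{K}}
\newcommand{\Top}{\mathcal{T}}
\newcommand{\jf}{\mathfrak{j}}
\newcommand{\hf}{\mathfrak{h}}
\newcommand{\ax}{\mathrm{ax}}
\newcommand{\BS}{\operatorname{BS}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}

\title{The Crow instability of thin antiparallel vortex columns}
\author{Claude}
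\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study the three-dimensional Euler equations near a steadily translating pair of antiparallel vortex columns.
The cores carry an arbitrary positive vorticity profile, which is smooth inside and may jump at the edge, and the ratio $\eps$ of core radius to separation is small.
We prove the long-wave instability predicted by Crow in 1970, together with his dispersion relation.
The linearized equations have a real positive eigenvalue for all axial wavenumbers from zero up to a cut-off, which we locate up to an error $O(\eps^2\log^2\eps)$, and its mode bends both cores symmetrically.
For smooth profiles which are constant near the axis we also construct solutions of the nonlinear equations which leave the pair along this mode.
The proof rests on an exact conjugation of the core flow to a circular one, a spectral gap which is uniform in the nonzero angular indices, and a subordination estimate for the axisymmetric waves, which have no gap.
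\end{abstract}

\section{Introduction}\label{sec:intro}

The wake of an aircraft rolls up into two antiparallel vortices, which develop a sinusoidal deformation, touch, and break into rings; see the review \cite{LLW}.
Crow \cite{Crow} explained the first stage as a linear instability.
For circulations $\pm\Gamma$, separation $b$, core radius $\eps b$ and axial wavenumber $\beta/b$ he found the growth rate
\begin{align}\label{eq:crow}
\frac{\Gamma}{2\pi b^2}\sqrt{\big(1-\beta^2K_0(\beta)-\beta K_1(\beta)+\varpi\big)\big(1+\beta K_1(\beta)-\varpi\big)},
\end{align}
where $K_0,K_1$ are modified Bessel functions and $\varpi\approx\frac12\beta^2\log\frac{1}{\eps\beta}$ describes the self-induction of a bent vortex.
His derivation replaces the vortices by curves and cuts off the divergent Biot--Savart integral, the cut-off being fitted to known results such as Kelvin's bending wave \cite{Kelvin}.
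The dependence of $\varpi$ on the core profile was obtained by formal asymptotics in \cite{WBZ,MS}.
In this article we ask whether \eqref{eq:crow} approximates a true eigenvalue of the linearized Euler equations.
We are not aware of an earlier proof of this, for any core profile.
\\

The steady pairs themselves are well understood as planar flows.
We refer to \cite{Turkington,HM} for their existence and to \cite{BNL,NV} for their planar stability.
In three dimensions, the spectral stability of a large class of single columns is due to Gallay and Smets \cite{GS1,GS2}, and unstable single columns with axial flow are constructed in \cite{AO}.
The criteria of \cite{FV,LH} give exponential growth near the hyperbolic stagnation points of a pair.
However, they concern short waves with vorticity outside the cores and do not produce the Crow mode.
For interacting filaments there is the asymptotic model of Klein, Majda and Damodaran \cite{KMD}, analyzed, e.g., in \cite{KPV}, which contains the leading order of \eqref{eq:crow}.
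A model of this type has been derived rigorously from the Gross--Pitaevskii equation \cite{JSm}.
For the Euler equations, the derivations of filament dynamics known to us assume that the vorticity stays concentrated \cite{JSe} or treat special symmetric solutions \cite{DDMW}.

Our main result is that \eqref{eq:crow} is correct, including the constant of \cite{WBZ,MS} and uniformly as $\beta\to0$.
For a class of smooth profiles we show in addition that the instability is realized by exact solutions of the Euler equations.
\\

The difficulty is that the eigenvalue is only of order $\eps^2$ relative to the rotation of the cores.
The strain exerted by the other vortex has the same order and acts as an unbounded perturbation.
Moreover, the frequencies of the axisymmetric Kelvin waves accumulate at zero, so the eigenvalue does not emerge from an isolated part of the spectrum.

We take the use of a gap which is uniform in the angular index from Halla \cite{Halla}, whose analysis of the modes of step index fibers also resembles ours in other respects.
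There, the part of the perturbation which is not small is absorbed into a rotationally symmetric selfadjoint problem, and the gradient fields are split off and rescaled.
The remaining coupling is integrated by parts and compared with the spectral gaps on the separated modes, uniformly in the angular index, in the sense of the local subordination of Mityagin and Siegl \cite{MSi}.
In our case the advection is absorbed by conjugating it exactly to a circular flow, and the gradient fields are the relabelings of particles along streamlines.
The theorems of \cite{Halla,MSi} do not apply, because the axisymmetric sector has no gap.
We show instead that the coupling to this sector is subordinate to its energy.
Two further ideas are borrowed: the description of perturbations by isovortical displacements \cite{Arnold,KC}, and the construction of nonlinear solutions from approximations of high order \cite{Grenier,DM}.
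\\

Section~\ref{sec:evp} contains the setting, the eigenvalue problem \eqref{eq:evp-full} and its reformulation \eqref{eq:evp}.
Section~\ref{sec:circ} collects properties of Bessel kernels and of the circular vortex, and constructs the steady pairs.
Section~\ref{sec:pert} estimates the perturbation on each family of modes.
In Section~\ref{sec:main} we reduce the problem to a $2\times2$ matrix and prove the main Theorems~\ref{thm:main} and~\ref{thm:nonlinear}.

\section{The modal eigenvalue problem}\label{sec:evp}

\subsection{Setting and assumptions}\label{subsec:setting}

Points of $\R^3$ are written as $(x,z)$, and $(r,\theta)$ are polar coordinates for $x\in\R^2$.
We set
\[
x^\perp:=(-x_2,x_1),\quad \nabla^\perp:=(-\partial_2,\partial_1),\quad
\partial_\theta:=x^\perp\cdot\nabla,\quad [X,Y]:=X\cdot\nabla Y-Y\cdot\nabla X .
\]
Let $B$ and $B_2$ be the discs with center $0$ and radii $1$ and $2$, and let $\|\cdot\|$ be the norm of $L^2(B)$.
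Let $G_0(x):=-\frac1{2\pi}\log|x|$ and $G_k(x):=\frac1{2\pi}K_0(k|x|)$ for $k>0$, and
\[
\BS\zeta:=-\nabla^\perp G_0*\zeta,\qquad T_kf:=f+\nabla G_k*\div f,\quad k\ge0 .
\]
The operators $T_k$ are selfadjoint on $L^2(\R^2;\C^2)$, and $T_0=\BS\curl$ is the planar Leray projection.

We choose units in which the cores have radius $1$, circulations $\pm2\pi$ and separation $1/\eps$, so that the prefactor in \eqref{eq:crow} is $\eps^2$.
The \emph{profile} is a radial function
\[
W\in C^\infty(\overline B),\qquad W>0\text{ in }B,\qquad \int_BW\,dx=2\pi,
\]
which we extend by zero.
It need not be monotone or vanish on $\partial B$; the choice $W=2$ gives vortex patches.
The circular vortex is $U_0:=\BS W=\Omega(r)x^\perp$, where $\Omega>0$ and $W=2\Omega+r\Omega'$.
A field of the form $g(r)e_\theta$ is called a \emph{swirl field}.
The mirror image of $x$ is $x^*:=Sx-\eps^{-1}e_1$ with $S:=\diag(-1,1)$.

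\begin{definition}\label{def:pair}
A family of thin pairs consists, for each small $\eps>0$, of an area preserving map $\Phi=\mathrm{id}+\varphi$ on $\overline B$, a swirl field $Z=\Omega_\eps(r)x^\perp$ and a speed $V\in\R$ with the following properties.
First, $\int_BW\varphi\,dx=0$ and
\begin{align}\label{eq:close}
\|\varphi\|_{H^3(B)}+\|\partial_\theta\varphi\|_{H^3(B)}+\|Z-U_0\|_{H^3(B)}+|V-\eps|=O(\eps^2).
\end{align}
Second, let $D:=\Phi(B)$, let $\zeta_+:=W\circ\Phi^{-1}$ in $D$ and $\zeta_+:=0$ elsewhere, and let $\zeta(x):=\zeta_+(x)-\zeta_+(x^*)$.
Then $U:=\BS\zeta+Ve_2$ is Lipschitz and
\begin{align}\label{eq:conj}
U\circ\Phi=D\Phi\,Z\quad\text{in }B .
\end{align}
\end{definition}

By \eqref{eq:conj} and the mirror symmetry, $\zeta$ is invariant under the flow of $U$.
Hence $(U,0)$ is a steady Euler flow with cores $D$ and $D^*$, and $\int x\zeta_+\,dx=0$.
Such a family exists for every profile, see Proposition~\ref{prop:exist}.
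We extend $\varphi$ by a fixed extension operator to a function in $H^3(\R^2)$ supported in $B_2$.
Then $\Phi$ is a $C^1$ diffeomorphism of $\R^2$ with $D\Phi=I+O(\eps^2)$.
From
\begin{align}\label{eq:Omega}
\Omega_\eps(x)=\int_0^1t\,(\curl Z)(tx)\,dt,\qquad r\Omega_\eps'=\curl Z-2\Omega_\eps,
\end{align}
we see that $\Omega_\eps-\Omega$ and $r(\Omega_\eps-\Omega)'$ are $O(\eps^2)$ uniformly on $B$.

The axial wavenumber is $k=\eps\beta$ with $0<\beta\le\beta_0$.
With Euler's constant $\gamma$ we set $\ell:=\log(1/\eps)$ and
\begin{gather}
\varpi:=\frac{\beta^2}{2}\Big(\log\frac2k-\gamma+\gamma_W\Big),\qquad \gamma_W:=\int_0^1\Omega(r)^2r^3\,dr,\label{eq:varpi}\\
a:=1-\beta^2K_0(\beta)-\beta K_1(\beta)+\varpi,\qquad c:=1+\beta K_1(\beta)-\varpi .\label{eq:ac}
\end{gather}
For patches $\gamma_W=1/4$, which is Kelvin's value.
We look for eigenvalues in the sector
\[
\Sigma:=\{\lambda\in\C\colon |\lambda|<\lambda_0,\ \Re\lambda>\delta|\lambda|\},
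\]
where $\lambda_0>0$ depends only on $W$ and is chosen in Lemma~\ref{lem:reduction}.

\medskip\noindent
\fbox{\begin{minipage}{0.97\textwidth}
The profile $W$, the family of pairs, and the numbers $\beta_0>0$ and $\delta\in(0,1/2)$ are arbitrary but fixed, and $\eps$ is small in terms of them.
The constants in $O(\cdot)$, $\lesssim$ and $\asymp$ may depend on these data, but not on $\eps$, $\beta$ or $\lambda$.
\end{minipage}}
\medskip

We will often use that $1+|\log\beta|\lesssim\log(1/k)$ and $k^2\log(1/k)\lesssim\beta\eps^2\ell$.

\subsection{Isovortical modes}

For a horizontal displacement $\xi\in L^2(D\cup D^*;\C^2)$ let $f:=-\zeta\xi^\perp$, so that $(f,0)=\xi\times\zeta e_3$, and let
\[
\mathbf u[\xi]:=(T_kf,\ ikG_k*\div f).
\]
This is the orthogonal projection of $(f,0)$ onto the fields $(v,w)\in L^2(\R^2;\C^3)$ with $\div v+ikw=0$.
The velocities $\mathbf u[\xi]e^{ikz}$ are the isovortical perturbations, i.e., those obtained by displacing the vortex lines.
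Their vorticity is supported in the closed cores.
The map $\xi\mapsto\mathbf u[\xi]$ is injective, because $k>0$.
The field $(v,w)e^{ikz+\lambda t}$ solves the Euler equations linearized at $(U,0)$ if, for some pressure $p$,
\begin{align}\label{eq:lin}
\lambda v+U\cdot\nabla v+v\cdot\nabla U+\nabla p=0,\qquad \lambda w+U\cdot\nabla w+ikp=0
\end{align}
in the sense of distributions on $\R^2$.
Our problem is thus to
\begin{align}\label{eq:evp-full}
\text{find $\lambda\in\C$ and $u=(v,w)=\mathbf u[\xi]\neq0$ which solve \eqref{eq:lin}.}
\end{align}

\subsection{The displacement formulation}

\begin{lemma}\label{lem:equiv}
The field $(v,w)=\mathbf u[\xi]$ solves \eqref{eq:lin} if and only if $\lambda\xi+[U,\xi]=v$ in $D\cup D^*$.
\end{lemma}
\begin{proof}
Write $v=f-\nabla q$ and $w=-ikq$ with $q:=-G_k*\div f\in H^1(\R^2)$.
The second equation in \eqref{eq:lin} says that $p=\lambda q+U\cdot\nabla q$.
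Let $L_Uf:=U\cdot\nabla f+(DU)^\top f$.
Since $U\cdot\nabla v+v\cdot\nabla U=L_Uv+\zeta v^\perp$ and $L_U\nabla q=\nabla(U\cdot\nabla q)$, the first equation becomes
\begin{align}\label{eq:f}
\lambda f+L_Uf+\zeta v^\perp=0\quad\text{in }\R^2 .
\end{align}
In the open cores $\zeta$ is $C^1$ and nonzero, $U\cdot\nabla\zeta=0$, and $DU$ is trace free.
So $L_Uf=-\zeta[U,\xi]^\perp$ there, and \eqref{eq:f} is equivalent to the stated equation.
Finally, if \eqref{eq:f} holds in the open cores, then it holds in $\R^2$.
To see this, multiply by cut-off functions which are constant along streamlines and increase to the indicator function of the cores.
These commute with $L_U$.
\end{proof}

The problem splits into the symmetric class $(+)$ and the antisymmetric class $(-)$, defined by $\xi(x^*)=\pm S\xi(x)$.
In either class we only keep the core $D$.
With $f=-\zeta_+\xi^\perp$ from now on, the horizontal velocity in $D$ is
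\begin{align}\label{eq:T}
(\Top f)(x):=(T_kf)(x)\pm\int_D\nabla^2G_k(x-y^*)Sf(y)\,dy .
\end{align}
The operator $\Top$ is selfadjoint on $L^2(D;\C^2)$, being a compression of $T_k$.

Next we pull back to the disc by $\xi\circ\Phi=D\Phi\,\eta$.
Since $\det D\Phi=1$ in $B$, we have
\begin{align}\label{eq:pullback}
(D\Phi)^\top(f\circ\Phi)=-W\eta^\perp ,
\end{align}
and \eqref{eq:conj} gives $[U,\xi]\circ\Phi=D\Phi\,[Z,\eta]$.
Here
\begin{align}\label{eq:bracket}
[Z,\eta]=\Omega_\eps\Dth\eta-r\Omega_\eps'\eta_re_\theta,\qquad
\Dth\eta:=(\partial_\theta\eta_r)e_r+(\partial_\theta\eta_\theta)e_\theta=\partial_\theta\eta-\eta^\perp .
\end{align}
Let $H:=L^2(B;\C^2)$, and let $H_\theta:=\{\eta\in H\colon\Dth\eta\in H\}$ carry the graph norm.
By Lemma~\ref{lem:equiv}, problem \eqref{eq:evp-full} is equivalent, in each class, to the problem to
\begin{align}\label{eq:evp}
\text{find }(\lambda,\eta)\in\C\times(H_\theta\setminus\{0\})\quad\text{such that}\quad A\eta=\lambda\eta,
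\end{align}
where
\[
A\eta:=-[Z,\eta]+\Kop\eta,\qquad \Kop\eta:=(D\Phi)^{-1}(\Top f)\circ\Phi .
\]
The unbounded part of $A$ commutes with rotations.
We compare $A$ with the operator of the circular vortex at $k=0$,
\[
A_0\eta:=-[U_0,\eta]+\Kop_0\eta,\qquad \Kop_0\eta:=-T_0(W\eta^\perp)|_B .
\]

\subsection{Angular separation}

Let $\Pi$ be the average over rotations, $\Pi':=1-\Pi$, $H_\ax:=\Pi H$ and $H':=\Pi'H$.
We introduce the forms
\[
\jf(\eta,\tilde\eta):=\int_BW\eta^\perp\cdot\overline{\tilde\eta}\,dx,\qquad
\hf(\eta,\tilde\eta):=\jf(A\eta,\tilde\eta).
\]
The form $\jf$ is skew-Hermitian.
It vanishes on $H_\ax\times H'$ and on pairs of swirl fields.
By \eqref{eq:pullback} and \eqref{eq:bracket},
\[
\hf(\eta,\tilde\eta)=-\jf(\Omega_\eps\Dth\eta,\tilde\eta)-\int_BWr\Omega_\eps'\eta_r\overline{\tilde\eta_r}\,dx+\langle\Top f,\tilde f\rangle_{L^2(D)} .
\]
Hence $\hf$ is Hermitian on $H_\theta$.
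The same holds for $\jf(A_0\cdot,\cdot)$.

Each $\eta\in H_\ax$ is the sum of $\eta_re_r$ and the swirl field $\sigma=\eta_\theta e_\theta$.
We have $-W\sigma^\perp=\nabla\chi$ with the potential $\chi(r):=-\int_r^1W\eta_\theta\,dr'\in H^1_0(B)$.
We define the norm
\[
\|\eta\|_\ax^2:=\int_BW|\eta_r|^2\,dx+k^2\|\chi\|^2
\quad\text{and}\quad
\|F\|_*:=\sup_{0\ne\eta\in H_\ax}\frac{|\jf(F,\eta)|}{\|\eta\|_\ax}\in[0,\infty],\quad F\in H .
\]

\section{Bessel kernels and the circular vortex}\label{sec:circ}

\subsection{Uniform bounds for the kernels}

\begin{lemma}\label{lem:bessel}
It holds that $|\nabla^nG_k(x)|+|\nabla^nG_0(x)|\lesssim|x|^{-n}$ for $1\le n\le4$.
For $|x|\le2/\eps$,
\begin{align}\label{eq:kernel-diff}
|G_k(x)|+k^{-2}|\nabla^2(G_k-G_0)(x)|\lesssim1+\big|\log(k|x|)\big|,\qquad
|\nabla^4(G_k-G_0)(x)|\lesssim k^2|x|^{-2}.
\end{align}
For $|x|\le4$,
\begin{align}\label{eq:kernel-near}
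2\pi\nabla^2(G_k-G_0)(x)=\frac{k^2}2\Big[\Big(\log\frac2{k|x|}-\gamma+\frac12\Big)I-\frac{x\otimes x}{|x|^2}\Big]+O\Big(k^4\log\frac1k\Big).
\end{align}
Further, with the Bessel functions evaluated at $\beta$,
\begin{gather}
2\pi\nabla^2G_k(e_1/\eps)=\eps^2\diag(\beta^2K_0+\beta K_1,-\beta K_1),\qquad
2\pi\nabla^2G_0(e_1/\eps)=\eps^2\diag(1,-1),\label{eq:kernel-far}\\
a\asymp\beta^2\ell,\qquad \varpi-1+\beta K_1\asymp\beta^2\ell,\qquad 0<\varpi\lesssim\ell,\qquad c\le2 .\label{eq:sizes}
\end{gather}
\end{lemma}
\begin{proof}
We use the convergent expansion \cite[\S10.31]{DLMF}
\[
K_0(t)=-\Big(\log\frac t2+\gamma\Big)\Big(1+\frac{t^2}4\Big)+\frac{t^2}4+t^4\big(g_1(t^2)+g_2(t^2)\log t\big)
\]
with entire functions $g_1,g_2$, and the exponential decay of $K_0$ and its derivatives at infinity.
Differentiation and scaling give all claims up to \eqref{eq:kernel-near}.
The identities $K_0'=-K_1$ and $(tK_1)'=-tK_0$ give \eqref{eq:kernel-far} and $0<\beta K_1<1$.
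They also give $\beta K_1=1+\frac12\beta^2\log\beta+O(\beta^2)$.
Together with $\beta^2K_0=-\beta^2\log\beta+O(\beta^2)$ and $\varpi=\frac12\beta^2(\ell-\log\beta+O(1))$ this yields \eqref{eq:sizes}.
\end{proof}

We also recall the regularity of transmission problems \cite[Ch.~4]{McLean}.
Let $n\ge0$ be an integer, let $g$ be supported in $\overline{B_2}$ and of class $H^n$ on both sides of $\partial B$, and let $h\in H^{n+1/2}(\partial B)$.
Then
\begin{align}\label{eq:transmission}
G_0*(g+h\delta_{\partial B})\ \text{ is of class $H^{n+2}$ on $B$ and on bounded parts of $\R^2\setminus\overline B$,}
\end{align}
with the corresponding estimates.

\subsection{The gap for nonzero angular indices}

The next lemma treats all nonzero angular indices at once.
For $n\in\{0,3\}$ let $Y^n:=\Pi'H^n(B;\C^2)$ and $Y^n_\theta:=\{\eta\in Y^n\colon\Dth\eta\in Y^n\}$.

\begin{lemma}\label{lem:gap}
The operator $A_0\colon Y^n_\theta\to Y^n$ is bounded.
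Its kernel consists of the constant fields, and its range is $\{F\in Y^n\colon\int_BWF\,dx=0\}$.
\end{lemma}
\begin{proof}
\emph{Step 1: the index is zero.}\quad
Boundedness follows from \eqref{eq:transmission}.
On scalar functions with vanishing angular means, $\partial_\theta$ is inverted by a weighted average of rotations, which is bounded in every Sobolev space.
Write $\eta=\nabla q+\nabla^\perp\psi$, where $q\in H^1_0(B)$ solves $\Delta q=\div\eta$ and $\psi\in\Pi'H^{n+1}(B)$.
This decomposition commutes with rotations.
Since $\div A_0\eta=-\Omega\partial_\theta\div\eta$, the operator $A_0$ is triangular in the variables $(\div\eta,\psi)$, and its first diagonal entry is an isomorphism.
The second one is given by
\[
A_0\nabla^\perp\psi=-\nabla^\perp\big(\Omega g+G_0*(W'g/r)\big),\qquad g:=\partial_\theta\psi\in\Pi'H^{n+1}(B),
\]
where $W'$ includes the interface term $-W(1)\delta_{\partial B}$.
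By \eqref{eq:transmission} the map $g\mapsto G_0*(W'g/r)$ is compact on $H^{n+1}(B)$.
Thus $A_0$ is Fredholm with index zero, and the fields in its kernel are divergence free.

\emph{Step 2: the kernel.}\quad
For a constant $e$ we have $T_0(We^\perp)=\BS(e\cdot\nabla W)=e\cdot\nabla U_0$, i.e., $A_0e=0$.
Conversely, let $A_0\nabla^\perp\psi=0$ and $\phi:=-G_0*(W'g/r)$, so that $\phi=\Omega g$ in $B$.
The angular Fourier coefficients $\phi_m$, $m\ne0$, solve
\[
\phi_m''+\frac{\phi_m'}r-\frac{m^2}{r^2}\phi_m=\frac{W'}{r\Omega}\phi_m\quad\text{on }(0,\infty).
\]
The function $\phi$ is smooth near $0$, and $\phi_m$ is a multiple of $r^{-|m|}$ for $r>1$.
For $m=1$ the equation has the positive solution $r\Omega$, which equals $1/r$ for $r>1$.
Substituting $\phi_m=r\Omega h$ and integrating by parts, we obtain
\[
\int_0^\infty(r\Omega)^2\Big(|h'|^2+\frac{m^2-1}{r^2}|h|^2\Big)r\,dr=0 .
\]
Hence $h=0$ for $|m|\ge2$, and $h$ is constant for $|m|=1$.
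So $g$ and $\psi$ are linear functions, and $\nabla^\perp\psi$ is constant.

\emph{Step 3: the range.}\quad
For constant $e$ we have $\jf(A_0\eta,e)=\overline{\jf(A_0e,\eta)}=0$.
Thus the range is contained in the stated space, and both have codimension two.
\end{proof}

\subsection{Existence of thin pairs}

The existence of concentrated pairs is classical \cite{Turkington,HM}.
We give a construction which also provides the conjugation \eqref{eq:conj} and the bound \eqref{eq:close}.

\begin{proposition}\label{prop:exist}
For every profile $W$ there exists a family of thin pairs.
\end{proposition}
\begin{proof}
Let $R:=\diag(1,-1)$.
We call a real field $X$ even if $X(Rx)=RX(x)$, and odd if $X(Rx)=-RX(x)$.
Axisymmetric even fields are radial, and axisymmetric odd fields are swirl fields.
The unknowns are an even field $\varphi$ with $\varphi,\partial_\theta\varphi\in H^3(B)$ and $\int W\varphi\,dx=0$, a swirl field $Z=\tilde\Omega x^\perp\in H^3(B)$, and $V\in\R$.
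For small $\varphi$ let $\zeta_+$ be the density of the push-forward of $W\,dx$ under $\Phi$.
Let $U_+:=\BS\zeta_+$, and let $U_-$ be the velocity induced by $-\zeta_+(x^*)$.
We solve
\begin{align}\label{eq:ift}
(U_++U_-)\circ\Phi+Ve_2-Z-\tilde\Omega\partial_\theta\varphi=0,\qquad \Pi\det D\Phi-1=0 .
\end{align}
The first expression is an odd field and the second is a radial function.

\emph{Step 1: smoothness.}\quad
We show that the left-hand sides are smooth functions of $(\varphi,Z,V,\eps)$ near $(0,U_0,0,0)$, with values in $H^3(B)\times H^2(B)$.
For the determinant this holds because $H^2$ is an algebra.

Identify $\R^2$ with $\C$.
Then $y:=\overline{U_+}\circ\Phi$ is the decaying solution of
$(1+\partial\varphi)\bar\partial y-\bar\partial\varphi\,\partial y=-iW/2$.
We seek it as $y=\mathcal Cg$ with the Cauchy transform $\mathcal Cg:=-4\partial G_0*g$.
The equation becomes
\[
g+(\partial\varphi)g-(\bar\partial\varphi)\,\partial\mathcal Cg=-iW/2 .
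\]
By \eqref{eq:transmission} it is solved by a Neumann series in the space of functions which are supported in $\overline{B_2}$ and are $H^2$ on both sides of $\partial B$.
Hence $y|_B\in H^3(B)$ is analytic in $\varphi$.
Moreover $\nabla y$ is bounded, so $U_+$ is Lipschitz.

With $J(x):=x^\perp/|x|^2$ we have
\[
U_-(\Phi(x))=-\frac\eps{2\pi}\int_BJ\big(e_1+\eps(\Phi(x)-S\Phi(x'))\big)W(x')\,dx'=-\eps e_2+O(\eps^2),
\]
which is analytic in $(\varphi,\eps)$.

Finally, \eqref{eq:Omega} and the Leibniz rule for $Z=\tilde\Omega x^\perp$ give $\|\tilde\Omega\|_{H^2}+\|r\nabla^3\tilde\Omega\|\lesssim\|Z\|_{H^3}$.
Since $\partial_\theta\varphi$ vanishes at $0$, we have $|\partial_\theta\varphi|\lesssim r\|\partial_\theta\varphi\|_{H^3}$.
Therefore the bilinear term satisfies $\|\tilde\Omega\partial_\theta\varphi\|_{H^3}\lesssim\|Z\|_{H^3}\|\partial_\theta\varphi\|_{H^3}$.

\emph{Step 2: the derivative.}\quad
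The first variation of $\zeta_+$ is $-\div(W\dot\varphi)$.
So the derivative of \eqref{eq:ift} with respect to the unknowns at $(0,U_0,0,0)$ is
\[
(\dot\varphi,\dot Z,\dot V)\mapsto(A_0\dot\varphi+\dot Ve_2-\dot Z,\ \div\Pi\dot\varphi).
\]
Let a right-hand side $(F,h)$ be given.
The radial field $\Pi\dot\varphi$ is determined by $h$.
The vector $\int WF\,dx$ is parallel to $e_2$ and determines $\dot V$.
Lemma~\ref{lem:gap} with $n=3$ then determines $\Pi'\dot\varphi$, which is real and even by uniqueness.
Lastly $\dot Z=A_0\Pi\dot\varphi-\Pi F$.
Thus the derivative is an isomorphism.

\emph{Step 3: conclusion.}\quad
The point $(\varphi,Z,V)=(0,U_0,\eps)$ solves \eqref{eq:ift} up to $O(\eps^2)$.
The implicit function theorem yields a solution which satisfies \eqref{eq:close}.
The first equation in \eqref{eq:ift} is \eqref{eq:conj}.
The flows of $U$ and $Z$ both preserve area, so $\det D\Phi$ is invariant under the flow of $Z$ and hence radial.
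By the second equation $\det D\Phi=1$ in $B$, and so $\zeta_+=W\circ\Phi^{-1}$.
\end{proof}

\section{The perturbation on the separated modes}\label{sec:pert}

\subsection{Subordination of the coupling}

\begin{lemma}\label{lem:coupling}
\begin{enumerate}[(a)]
\item $\|(\Kop-\Kop_0)\eta\|\lesssim\eps^2\ell\|W\eta\|$ for $\eta\in H$, and $\|(A-A_0)\eta\|\lesssim\eps^2\ell\|\eta\|_{H_\theta}$ for $\eta\in H_\theta$.
\item If $\sigma$ is a swirl field with potential $\chi$, then $\|A\sigma\|\lesssim k^2\|\chi\|$ and $\|\Pi'A\sigma\|\lesssim\eps k^2\|\chi\|$.
\item $\|\Pi'A\eta\|\lesssim\eps^2\ell\|\eta\|_\ax$ for $\eta\in H_\ax$, and $\|A\eta'\|_*\lesssim\eps^2\ell\|\eta'\|$ for $\eta'\in H'\cap H_\theta$.
\item $\hf(\eta,\eta)\gtrsim\|\eta\|_\ax^2$ for $\eta\in H_\ax$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{(a).}\quad
By Lemma~\ref{lem:bessel}, the integral operator in \eqref{eq:T} has norm $O(\eps^2)$ on $L^2(D)$, and $T_k-T_0$ has norm $O(k^2\log\frac1k)$ there.
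It remains to consider $T_0f=f-\nabla q$.
Let $F:=-W\eta^\perp$, $\tilde q:=q\circ\Phi$ and
\[
M:=\det(D\Phi)\,\big((D\Phi)^\top D\Phi\big)^{-1}=I+O(\eps^2).
\]
By \eqref{eq:pullback} we have $\div M(F-\nabla\tilde q)=0$ in $\R^2$, and $(D\Phi)^{-1}(T_0f)\circ\Phi=M(F-\nabla\tilde q)$ in $B$.
The energy estimate for this equation shows that $M(F-\nabla\tilde q)-T_0F$ has $L^2$ norm $O(\eps^2\|F\|)$.
This proves the first bound.
The second one follows with \eqref{eq:bracket}.

\emph{(b).}\quad
We have $[Z,\sigma]=0$, and $f=\nabla X$ with $X:=\chi\circ\Phi^{-1}\in H^1_0(D)$ by \eqref{eq:pullback}.
Integration by parts gives $T_k\nabla X=k^2\nabla G_k*X$, and hence
\begin{align}\label{eq:gradient}
\Top\nabla X=k^2\nabla\mathcal GX,\qquad
(\mathcal GX)(x):=\int_D\big(G_k(x-y)\pm G_k(x-y^*)\big)X(y)\,dy .
\end{align}
Thus $k^{-2}A\sigma$ is obtained from $\chi$ by the integral operator on $B$ with kernel
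\[
D\Phi(x)^{-1}\big[\nabla G_k(\Phi(x)-\Phi(y))\pm\nabla G_k(\Phi(x)-\Phi(y)^*)\big]
=\nabla G_k(x-y)+O\Big(\frac{\eps^2}{|x-y|}+\eps\Big).
\]
Both bounds follow, because $|\nabla G_k(x)|\lesssim1/|x|$ and $\nabla G_k*\chi$ is axisymmetric.

\emph{(c).}\quad
The operators $[Z,\cdot]$ and $\Kop_0$ preserve $H_\ax$.
So the first bound follows from (a) applied to $\eta_re_r$ and (b) applied to $\eta_\theta e_\theta$.
The second one follows from $|\jf(A\eta',\eta)|=|\jf(\Pi'A\eta,\eta')|$.

\emph{(d).}\quad
Write $\eta=\eta_re_r+\sigma$.
The field $W\eta_re_\theta$ is divergence free, so $\Kop_0(\eta_re_r)=-W\eta_re_\theta$.
With $W-r\Omega'=2\Omega$ and (a) we get
\[
\hf(\eta_re_r,\eta_re_r)=\int_B2\Omega W|\eta_r|^2\,dx+O(\eps^2\ell)\|\eta\|_\ax^2 .
\]
By \eqref{eq:kernel-diff} the norm of $\mathcal G$ on $L^2(D)$ is $O(\log\frac1k)$.
Since $-\Delta\mathcal GX=X-k^2\mathcal GX$ in $D$, \eqref{eq:gradient} yields
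\[
\hf(\sigma,\sigma)=k^2\langle X-k^2\mathcal GX,X\rangle_{L^2(D)}=\big(1+O(\eps^2\ell)\big)k^2\|\chi\|^2 .
\]
The mixed terms are $O(k)\|\eta\|_\ax^2$ by (b).
\end{proof}

\subsection{The axisymmetric waves}

Let $A_\ax:=\Pi A|_{H_\ax}$, which is a bounded operator.
The following estimate replaces the missing gap.
Its constant does not deteriorate as $\lambda\to0$.

\begin{lemma}\label{lem:ax}
If $\Re\lambda>\delta|\lambda|$, then $\lambda-A_\ax$ is boundedly invertible on $H_\ax$, and
$\|(\lambda-A_\ax)^{-1}\Pi F\|_\ax\lesssim\|F\|_*$ for all $F\in H$.
\end{lemma}
\begin{proof}
If $(\lambda-A_\ax)\eta=\Pi F$, then $\lambda\jf(\eta,\eta)-\hf(\eta,\eta)=\jf(F,\eta)$.
We multiply by $\bar\lambda$ and take real parts.
As $\jf(\eta,\eta)$ is purely imaginary, this gives
\[
\Re\lambda\;\hf(\eta,\eta)\le|\lambda|\,\|F\|_*\|\eta\|_\ax .
\]
Lemma~\ref{lem:coupling}(d) yields the estimate, and with $F=0$ the injectivity.

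It remains to show that $\lambda-A_\ax$ is Fredholm with index zero.
Let $N$ be defined as $A_\ax$, but with $k=0$ in \eqref{eq:T}.
Then $A_\ax-N$ is compact by \eqref{eq:kernel-diff}.
The operator $N$ annihilates swirl fields, since $T_0$ annihilates gradients.
For $k=0$ the field $\Top f$ is divergence free, and so is $\Kop\eta$, because $\Phi$ preserves area.
An axisymmetric divergence free field in $H$ is a swirl field.
So by \eqref{eq:bracket} the range of $N$ consists of swirl fields.
Hence $N^2=0$, and $\lambda-N$ is invertible.
\end{proof}

\subsection{The bending modes}

The rigid displacements $\xi=e_i$ of $D$ correspond to $\tau_i:=(D\Phi)^{-1}e_i$, $i=1,2$.
These fields are divergence free, and $\tau_i=e_i+O(\eps^2)$ in $H_\theta$ by \eqref{eq:close}.
Hence $\sigma_i:=\Pi\tau_i$ is a swirl field of size $O(\eps^2)$.
We set
\[
t_i:=\tau_i-\sigma_i\in H',\qquad\text{so that}\qquad \jf(t_i,t_j)=\jf(\tau_i,\tau_j)=2\pi\,e_i^\perp\cdot e_j .
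\]
In the class $(\pm)$ let
\begin{align}\label{eq:h}
h_1:=\varpi-1\mp\beta K_1(\beta),\qquad h_2:=\varpi+1\mp\big(\beta^2K_0(\beta)+\beta K_1(\beta)\big).
\end{align}
We use the weights $(\beta_1,\beta_2):=(1,\beta)$ in the class $(+)$ and $(\beta_1,\beta_2):=(\beta,1)$ in the class $(-)$.
The weight $\beta$ marks the displacement which translates the pair as a whole.

\begin{proposition}\label{prop:bending}
For $i,j\in\{1,2\}$ it holds that
\[
\|At_i\|+\|At_i\|_*\lesssim\beta_i\eps^2\ell,\qquad
\hf(t_i,t_j)=2\pi\eps^2h_i\delta_{ij}+O(\beta_i\beta_j\eps^4\ell).
\]
\end{proposition}
\begin{proof}
\emph{Step 1: an exact formula.}\quad
We have $D\Phi\,A\tau_i=F_i\circ\Phi$ with $F_i:=\partial_iU-\Top(\zeta_+e_i^\perp)$, and $\partial_iU=T_0(\zeta e_i^\perp)$.
So the planar self-interaction of the core cancels.
Since $Se_1^\perp=e_1^\perp$ and $Se_2^\perp=-e_2^\perp$, we obtain for $x\in D$
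\begin{align}\label{eq:Fi}
F_i(x)=-\int_D\big[\nabla^2(G_k-G_0)(x-y)+\nabla^2\tilde G_i(x-y^*)\big]e_i^\perp\,\zeta_+(y)\,dy,
\end{align}
where $\tilde G_1:=G_0\pm G_k$ and $\tilde G_2:=G_0\mp G_k$.
Note that $\tilde G_i=G_0-G_k$ precisely for the index which carries the weight $\beta$.

\emph{Step 2: the residuals.}\quad
By \eqref{eq:Fi} and Lemma~\ref{lem:bessel} we have $|F_i|\lesssim k^2\log\frac1k$ for that index, and $|F_i|\lesssim k^2\log\frac1k+\eps^2$ for the other one.
Lemma~\ref{lem:coupling}(b) gives $\|A\sigma_i\|\lesssim k^2\eps^2$.
Hence $\|At_i\|\lesssim\beta_i\eps^2\ell$.
For $\eta=\eta_re_r+\sigma\in H_\ax$ the symmetry of $\hf$ and Lemma~\ref{lem:coupling}(b) yield
\[
|\jf(At_i,\eta)|\le|\jf(At_i,\eta_re_r)|+|\jf(\Pi'A\sigma,t_i)|\lesssim(\|At_i\|+\eps k)\|\eta\|_\ax .
\]
As $\eps k=\beta\eps^2$, the first claim follows.

\emph{Step 3: the matrix elements.}\quad
The bound on $A\sigma_i$ shows that $\hf(t_i,t_j)=\hf(\tau_i,\tau_j)+O(\beta^2\eps^4)$.
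By \eqref{eq:Fi},
\[
\hf(\tau_i,\tau_j)=\int_D\int_De_j^\perp\cdot\big[\nabla^2(G_k-G_0)(x-y)+\nabla^2\tilde G_i(x-y^*)\big]e_i^\perp\,\zeta_+(x)\zeta_+(y)\,dx\,dy .
\]
In the first term we insert \eqref{eq:kernel-near} and pull back to $B\times B$.
Replacing $\Phi(x)-\Phi(y)$ by $x-y$ changes the bracket in \eqref{eq:kernel-near} by $O(\eps^2)$.
By rotational symmetry $(x-y)\otimes(x-y)/|x-y|^2$ then averages to $I/2$.
The function $G_0*W$ vanishes on $\partial B$, so
\[
-\frac1{4\pi^2}\int_B\int_BW(x)W(y)\log|x-y|\,dx\,dy=\frac1{2\pi}\int_BW\,(G_0*W)\,dx=\frac1{2\pi}\int_B|U_0|^2\,dx=\gamma_W .
\]
Thus the first term equals $2\pi\eps^2\varpi\delta_{ij}+O(\beta^2\eps^4\ell)$.

In the second term we have $x-y^*=e_1/\eps+x-Sy$, and we expand about $e_1/\eps$.
The linear terms integrate to zero, because $\int x\zeta_+\,dx=0$.
The remainder is bounded by $|\nabla^4\tilde G_i|\lesssim\beta_i^2\eps^4$.
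By \eqref{eq:kernel-far} the constant term contributes $2\pi\eps^2(h_i-\varpi)\delta_{ij}$.

This proves the second claim with the error $O(\beta_i^2\eps^4\ell)$.
Since $\hf$ is Hermitian, the error is also $O(\beta_j^2\eps^4\ell)$, and hence $O(\beta_i\beta_j\eps^4\ell)$.
\end{proof}

\section{The instability}\label{sec:main}

\subsection{Reduction to a matrix eigenvalue problem}

Let $H_{\mathrm b}:=\operatorname{span}\{t_1,t_2\}$ and $H_{\mathrm f}:=\{\eta\in H'\colon\jf(\eta,t_1)=\jf(\eta,t_2)=0\}$.
Then
\[
H=H_{\mathrm b}\oplus H_\ax\oplus H_{\mathrm f}
\]
is a $\jf$-orthogonal decomposition into bending, axisymmetric and fast displacements.
We abbreviate $\kappa:=\eps^2\ell^2$.

\begin{lemma}\label{lem:reduction}
There exists $\lambda_0>0$, depending only on $W$, such that the following holds in both classes.
For $\lambda=\eps^2s\in\Sigma$ and $i=1,2$ there is a unique $y_i=y_{i,\ax}+y_{i,\mathrm f}\in H_\ax\oplus(H_{\mathrm f}\cap H_\theta)$ with $(\lambda-A)(t_i+y_i)\in H_{\mathrm b}$.
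It satisfies
\begin{align}\label{eq:y}
\|y_{i,\ax}\|_\ax+\|y_{i,\mathrm f}\|\lesssim\beta_i\eps^2\ell .
\end{align}
The matrix $E_{ij}:=(2\pi\eps^2)^{-1}\jf\big((\lambda-A)(t_i+y_i),t_j\big)$ is holomorphic in $\lambda$, and
\begin{align}\label{eq:E}
E=\begin{pmatrix}-h_1&s\\-s&-h_2\end{pmatrix}+\big(O(\kappa\beta_i\beta_j)\big)_{i,j} .
\end{align}
The kernel of $\lambda-A$ consists of the fields $\sum_i\alpha_i(t_i+y_i)$ with $\sum_i\alpha_iE_{ij}=0$ for $j=1,2$.
\end{lemma}
\begin{proof}
Let $Q$ be the projection of $H'$ onto $H_{\mathrm f}$ along $H_{\mathrm b}$, and let $Q_0\eta:=\eta-\frac1{2\pi}\int W\eta\,dx$.
Then $Q-Q_0=O(\eps^2)$ as an operator from $H'$ to $H_\theta$.
By Lemma~\ref{lem:gap} with $n=0$ we can choose $\lambda_0$ such that
\[
Q_0(\lambda-A_0)Q_0+1-Q_0\colon H'\cap H_\theta\to H'
\]
has a uniformly bounded inverse for $|\lambda|\le\lambda_0$.
By Lemma~\ref{lem:coupling}(a) the same is true for $Q\Pi'(\lambda-A)Q+1-Q$.
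Hence it is true for $Q\Pi'(\lambda-A)\colon H_{\mathrm f}\cap H_\theta\to H_{\mathrm f}$.

For $t\in H_{\mathrm b}$ the condition $(\lambda-A)(t+y_\ax+y_{\mathrm f})\in H_{\mathrm b}$ reads
\[
y_\ax=(\lambda-A_\ax)^{-1}\Pi A(t+y_{\mathrm f}),\qquad
Q\Pi'(\lambda-A)y_{\mathrm f}=Q\Pi'A(t+y_\ax).
\]
We insert the first equation into the second one.
By Lemmas~\ref{lem:coupling}(c) and~\ref{lem:ax}, the operator $Q\Pi'A(\lambda-A_\ax)^{-1}\Pi A$ has norm $O(\eps^4\ell^2)$ on $H_{\mathrm f}$.
A Neumann series therefore gives a unique solution, which is holomorphic in $\lambda$ and satisfies
\[
\|y_{\mathrm f}\|\lesssim\|At\|+\eps^2\ell\|At\|_*,\qquad
\|y_\ax\|_\ax\lesssim\|At\|_*+\eps^2\ell\|y_{\mathrm f}\| .
\]
With Proposition~\ref{prop:bending} we obtain \eqref{eq:y}.
The description of the kernel follows, because $\jf$ is nondegenerate on $H_{\mathrm b}$.
Finally, $\jf(y_i,t_j)=0$ gives
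\[
2\pi\eps^2E_{ij}=\lambda\jf(t_i,t_j)-\hf(t_i,t_j)-\overline{\jf(At_j,y_i)},
\]
and
\[
|\jf(At_j,y_i)|\lesssim\|At_j\|_*\|y_{i,\ax}\|_\ax+\|At_j\|\,\|y_{i,\mathrm f}\|\lesssim\beta_i\beta_j\eps^4\ell^2 .
\]
So Proposition~\ref{prop:bending} yields \eqref{eq:E}.
\end{proof}

\subsection{Main results}

\begin{theorem}\label{thm:main}
Consider a family of thin pairs in the setting of Section~\ref{subsec:setting}, and let $a,c$ be given by \eqref{eq:varpi}, \eqref{eq:ac}.
There exist $\eps_0,C>0$ such that for all $\eps<\eps_0$ and all $k=\eps\beta$ with $0<\beta\le\beta_0$:
\begin{enumerate}[I.]
\item If $c\ge C\eps^2\ell^2$, then \eqref{eq:evp-full} has exactly one eigenvalue $\lambda$ in $\Sigma$.
It is real and positive, and
\[
|\lambda^2-\eps^4ac|\le C\eps^6\ell^2a .
\]
\item The corresponding mode $u$ is symmetric and unique up to a factor.
It can be normalized such that $\|u-\mathbf u[\xi_{\mathrm C}]\|_{L^2(\R^2)}\le C\eps\ell$, where $\xi_{\mathrm C}$ is the rigid displacement which equals $(\sqrt a,\sqrt c)$ on $D$ and $(-\sqrt a,\sqrt c)$ on $D^*$.
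Here $\|\mathbf u[\xi_{\mathrm C}]\|_{L^2(\R^2)}\asymp1$.
\item If $c\le-C\eps^2\ell^2$, then \eqref{eq:evp-full} has no eigenvalue in $\Sigma$.
\item The function $\beta\mapsto c$ has a single zero $\beta_\eps=(2+o(1))\ell^{-1/2}$.
Case I applies for all $0<\beta\le\beta_\eps-C\eps^2\ell^2$, and case III for all $\beta\ge\beta_\eps+C\eps^2\ell^2$.
The supremum over $\beta$ of the eigenvalue in I is $(1+o(1))\eps^2$ as $\eps\to0$.
\end{enumerate}
\end{theorem}
\begin{proof}
\emph{The determinant.}\quad
In both classes $\beta_1\beta_2=\beta$, and $|h_1|\beta_2^2+|h_2|\beta_1^2\lesssim\beta^2\ell$ by \eqref{eq:sizes}.
Hence \eqref{eq:E} gives
\begin{align}\label{eq:det}
\det E=s^2+h_1h_2+O\big(\kappa(|s|^2+\beta^2\ell)\big).
\end{align}
We also note that
\begin{align}\label{eq:sector}
|s^2+d|\gtrsim|s|^2+d\qquad\text{if }\Re s>\delta|s|\text{ and }d\ge0 .
\end{align}
In the class $(-)$ we have $h_1\asymp\beta^2\ell$ and $h_2\ge1$.
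By \eqref{eq:det} and \eqref{eq:sector} this class has no eigenvalue in $\Sigma$.
In the class $(+)$ we have $h_1=-c$ and $h_2=a\asymp\beta^2\ell$.
With $s=\sqrt a\,\nu$ we obtain
\begin{align}\label{eq:det-sym}
a^{-1}\det E=\nu^2-c+O\big(\kappa(|\nu|^2+1)\big).
\end{align}

\emph{I.}\quad
Since $c\le2$, every zero of \eqref{eq:det-sym} satisfies $|\nu|\le2$ and $|\nu^2-c|\lesssim\kappa$.
As $\Re\nu>0$, it follows that $|\nu-\sqrt c|\lesssim\kappa/\sqrt c$.
For large $C$, all zeros thus lie in the disc $|\nu-\sqrt c|<\sqrt c/2$.
The closure of this disc corresponds to a subset of $\Sigma$.
On its boundary $|\nu^2-c|\ge3c/4$, which exceeds the error term in \eqref{eq:det-sym}.
By Rouch\'e's theorem there is exactly one zero.
It is real, because $A$ commutes with complex conjugation.
The estimate follows from $\lambda^2=\eps^4a\nu^2$.

\emph{II.}\quad
We have $E_{22}=-a+O(\kappa\beta^2)\ne0$.
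So the kernel in Lemma~\ref{lem:reduction} is one-dimensional, and it is spanned by the coefficient vector
\[
\alpha=a^{-1/2}(-E_{22},E_{12})=(\sqrt a,\nu)+O(\kappa)=(\sqrt a,\sqrt c)+O(\eps\ell).
\]
From $c>0$ we get $\varpi<2$ and $\beta\lesssim\ell^{-1/2}$.
Hence $a+c=2-\beta^2K_0(\beta)=2+o(1)$.
The squared norm of $\mathbf u[\xi_{\mathrm C}]$ is $2\langle\Top f,f\rangle_{L^2(D)}$, which by Lemma~\ref{lem:coupling}(a) equals $(a+c)\|W\|^2+o(1)$.

The eigenfunction differs from $\sum_i\alpha_i\tau_i$ by $\sum_i\alpha_i(y_i-\sigma_i)$.
The velocity generated by a displacement $\eta$ has $L^2$ norm $O(\|W\eta\|)$.
For a swirl field it also has norm $O(k\|\chi\|)$, since $(\nabla X,0)$ and $(0,-ikX)$ have the same divergence free projection.
By \eqref{eq:y} the velocity generated by $y_i-\sigma_i$ is therefore $O(\eps^2\ell)$.

\emph{III.}\quad
By \eqref{eq:sector} we have $|\nu^2-c|\gtrsim|\nu|^2+|c|$.
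For large $C$ this exceeds the error term in \eqref{eq:det-sym}.

\emph{IV.}\quad
We have $c\to2$ as $\beta\to0$, and
\[
-\frac{dc}{d\beta}=\beta K_0(\beta)+\beta\Big(\log\frac2k-\gamma+\gamma_W-\frac12\Big)\gtrsim\beta\ell .
\]
For $\beta\lesssim\ell^{-1/2}$ it holds that $c=2-\beta^2\ell/2+o(1)$.
This gives the zero $\beta_\eps$, and $-dc/d\beta\ge1$ for $\beta\ge\beta_\eps/2$.
The two ranges of $\beta$ follow.
Finally, on $(0,\beta_\eps)$ the function $c$ takes all values in $(0,2)$ while $a+c=2+o(1)$.
Hence $\sup ac=1+o(1)$.
\end{proof}

The eigenvalue of Theorem~\ref{thm:main} need not be the largest growth rate among the perturbations of period $2\pi/k$.
Nevertheless the nonlinear equations have solutions which follow it.
Let $\mathbb M:=\R^2\times(\R/\frac{2\pi}k\Z)$.

\begin{theorem}\label{thm:nonlinear}
Assume in addition that $W\in C^\infty(\R^2)$ and that $W$ is constant near $0$.
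Let $(\lambda,u)$ be as in Theorem~\ref{thm:main}.I and II, and let $n\ge3$ be an integer.
Then $U$ and $u$ are smooth, and there exist $t_0\in\R$ and a solution $u_{\mathrm E}$ of the Euler equations on $(-\infty,t_0]\times\mathbb M$ such that
\[
\big\|u_{\mathrm E}(t)-(U,0)-e^{\lambda t}\Re(ue^{ikz})\big\|_{H^n(\mathbb M)}\le e^{3\lambda t/2}\qquad\text{for all }t\le t_0 .
\]
In particular, there are initial data arbitrarily close to the pair in $H^n(\mathbb M)$ whose solutions reach a fixed $L^2$ distance from all flows which are independent of $z$.
\end{theorem}
\begin{proof}
In this proof $\eps$ and $k$ are fixed, and constants may depend on them.

\emph{Step 1: the steady flow.}\quad
Let $U=\nabla^\perp\psi$.
The curves $\Phi(\{|x|=r\})$, $0<r\le1$, are regular level curves of $\psi$ and enclose the areas $\pi r^2$.
Suppose that $\psi\in C^{m,1/2}$ with $m\ge1$.
By the implicit function theorem the enclosed area is a $C^{m,1/2}$ function of the level.
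So $|\Phi^{-1}|$ is locally $C^{m,1/2}$ on $\overline D\setminus\{\Phi(0)\}$.
Our assumptions on $W$ then give $\zeta\in C^{m,1/2}(\R^2)$, and thus $\psi\in C^{m+2,1/2}$.
Hence $U$ and $\partial D$ are smooth, and all derivatives of $U$ are bounded.

By \eqref{eq:conj} the flow $X_t$ of $U$ satisfies $|DX_t|\lesssim1+|t|$ on the closed cores.
By the variational equations and induction, all derivatives of $X_t$ grow at most polynomially there.

\emph{Step 2: the linearized vorticity equation.}\quad
For $j\in\Z$ and $m\ge0$ let $\mathcal H^m_j$ be the space of divergence free fields $\omega(x)e^{ijkz}$, where $\omega\in H^m(\R^2;\C^3)$ is supported in the closed cores and, if $j=0$, has vanishing integral.
The associated velocity $u_\omega$ lies in $H^{m+1}(\mathbb M)$ and depends boundedly on $\omega$.
The linearized operator is
\[
\mathcal L\omega:=-[U,\omega]-[u_\omega,\zeta e_3],\qquad
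[u_\omega,\zeta e_3]=(u_\omega\cdot\nabla\zeta)e_3-ijk\,\zeta u_\omega .
\]
By Step 1 the first term generates a polynomially bounded group on $\mathcal H^m_j$.
The second term gains one derivative and is compact.
By the analytic Fredholm theorem, $(\nu-\mathcal L)^{-1}$ is meromorphic in $\Re\nu>0$ on each $\mathcal H_j^m$.
Its poles are among those on $\mathcal H^0_j$.

Let $\mu>0$, $d\in\mathbb N_0$ and $F\in\mathcal H_j^\infty:=\bigcap_m\mathcal H^m_j$.
Then the integral
\[
\omega(t):=\frac{d!}{2\pi i}\oint\frac{e^{\nu t}}{(\nu-\mu)^{d+1}}(\nu-\mathcal L)^{-1}F\,d\nu
\]
over a small circle around $\mu$ solves $\partial_t\omega-\mathcal L\omega=t^de^{\mu t}F$.
Whether or not $\mu$ is a pole, $\omega(t)$ equals $e^{\mu t}$ times a polynomial in $t$ with coefficients in $\mathcal H^\infty_j$.

The vorticity $\omega$ of $ue^{ikz}$ lies in $H^{-1}$, is supported in the closed cores, and solves $\lambda\omega+[U,\omega]=-[ue^{ikz},\zeta e_3]$.
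The distributions in $H^{-1}$ with this support form the dual of $H^1(D\cup D^*)$, so the transport group is polynomially bounded on them as well.
Hence $\omega$ is obtained by applying the Laplace transform of this group to the right-hand side, and it is as regular as $u$.
By induction $\omega\in\mathcal H^\infty_1$.

\emph{Step 3: approximate solutions.}\quad
Let $u_1:=e^{\lambda t}\Re(ue^{ikz})$ and $\omega_1:=\curl u_1$.
For $l\ge2$ we solve
\[
\partial_t\omega_l-\mathcal L\omega_l=-\sum_{i=1}^{l-1}\curl(\omega_{l-i}\times u_i),\qquad u_l:=u_{\omega_l}.
\]
By induction and Step 2 there is a real solution which equals $e^{l\lambda t}$ times a polynomial in $t$ with coefficients in $\bigoplus_{|j|\le l}\mathcal H^\infty_j$.
For $N\ge2$ let $u^N:=(U,0)+u_1+\dots+u_N$.
This field solves the Euler equations up to a residual $R^N$, which is the Leray projection of the sum of $\omega_l\times u_i$ over $i,l\le N$ with $i+l>N$.
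So there exists $t_N<0$ such that for $t\le t_N$
\[
\|R^N(t)\|_{H^n}\le e^{N\lambda t},\qquad \|\nabla u^N(t)\|_{W^{n,\infty}}\le\|\nabla U\|_{W^{n,\infty}}+1 .
\]

\emph{Step 4: the exact solution.}\quad
For $T>|t_N|$ let $u^N+g$ be the local solution of the Euler equations with $g(-T)=0$.
The standard energy estimate \cite[Ch.~3]{MB} reads
\[
\frac d{dt}\|g\|_{H^n}\le C_n\big(\|\nabla u^N\|_{W^{n,\infty}}+\|g\|_{H^n}\big)\|g\|_{H^n}+\|R^N\|_{H^n}.
\]
The number $M:=C_n(\|\nabla U\|_{W^{n,\infty}}+2)$ does not depend on $N$, so we may fix $N$ with $N\lambda\ge M+1$.
As long as $\|g\|_{H^n}\le1$ and $t\le t_N$,
\[
\|g(t)\|_{H^n}\le\int_{-\infty}^te^{M(t-t')}e^{N\lambda t'}\,dt'\le e^{N\lambda t}<1 .
\]
Thus $g$ exists on $[-T,t_N]$ and obeys this bound there.
By local compactness a subsequence converges as $T\to\infty$ to a solution on $(-\infty,t_N]$ with the same bound.
We let $u_{\mathrm E}:=u^N+g$ for this limit.
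Then $\|u_2+\dots+u_N+g\|_{H^n}\le e^{3\lambda t/2}$ for all sufficiently negative $t$, which is the asserted estimate.

For the last statement, fix $t_1\le t_0$ so negative that the first axial Fourier coefficient of $u_{\mathrm E}(t_1)$ is nonzero, and take the initial data $u_{\mathrm E}(t)$ with $t\to-\infty$.
\end{proof}

\begin{remark}
In dimensional variables $\eps^2\sqrt{ac}$ is exactly Crow's growth rate \eqref{eq:crow}.
At the maximal growth rate both $a$ and $c$ tend to $1$.
So by Theorem~\ref{thm:main}.II the cores are displaced in planes whose inclination to the plane of the pair tends to $45^\circ$.
\end{remark}

\begin{remark}
Theorem~\ref{thm:main} makes no statement about eigenvalues outside $\Sigma$, about wavelengths comparable to the core radius, where the elliptic instability occurs \cite{LLW}, or about pairs which are not thin.
Theorem~\ref{thm:nonlinear} describes the departure from the pair, but not the later approach of the two cores.
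\end{remark}

\end{document}
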